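\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\DeclareMathOperator{\Hom}{Hom}
\newcommand{\intHom}{\underline{\Hom}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\M}{\mathcal M}
\newcommand{\h}{\mathsf h}
\newcommand{\gen}[1]{\langle #1\rangle}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{warning}[theorem]{Warning}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\title{Liquid modules and Hefer's lemma}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section*{Preface}

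These notes are a complement to Scholze's lectures \cite{Analytic}, which present joint work with Clausen. The main theorem there constructs liquid modules over a ring of overconvergent integral Laurent series in one variable, and thereby over the real numbers. We determine exactly which coefficientwise growth conditions on integral power series, in any number of variables, lead to such a theory. The proof does not use the theorem that it generalizes. It relies on the basic formalism of condensed modules and on the Breen--Deligne resolution.

\section{Lecture I: Introduction}

Which infinite sums can one declare convergent, if the complete modules are to form an abelian category?

Over the real numbers, $\ell^1$-sums do not work, because of Ribe's extension \cite{Ribe}. Clausen and Scholze prove that $\ell^{<p}$-sums do work for $0<p\leq 1$, \cite[Theorem 6.5]{Analytic}. They deduce this, by setting $T=\frac 12$, from the arithmetic statement \cite[Theorem 6.10]{Analytic}, which we now recall.

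For a profinite set $S$, the free condensed abelian group $\Z[S]$ is a union of profinite sets $\Z[S]_{\leq n}$, whose points are the finite sums of $\ell^1$-norm at most $n$, \cite[Proposition 2.1]{Analytic}. Fix $0<r<1$. Their theorem says that the Laurent series $\sum \mu_nT^n$ with $\mu_n\in \Z[S]$ and $\|\mu_n\|=O(s^{-n})$ for some $s>r$ are the free modules of an analytic ring.

The proof is closely adapted to this example. It uses Harbater's theorem that $\Z((T))_{>r}$ is a principal ideal domain, and it uses that multiplication by $T$ rescales all norms. But the statement makes sense for any growth condition and any number of variables. Fix $d\geq 1$, and let $R=\Z[t]=\Z[t_1,\ldots,t_d]$.

\begin{definition} A \emph{K\"othe ring} is a ring $R\subset A\subset \Z[[t]]$ that contains, along with $f=\sum f_\alpha t^\alpha$, every $g\in\Z[[t]]$ with $|g_\alpha|\leq |f_\alpha|$ for all $\alpha\in\N^d$. A \emph{majorant} is an element of $A$ with nonnegative coefficients. For a profinite set $S$, let
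\[
\M_A[S]=\bigcup_w\ \prod_{\alpha\in \N^d}\Z[S]_{\leq w_\alpha}\, t^\alpha\subset \Z[S][[t]],
\]
where $w$ runs over the majorants. A condensed $R$-module $V$ is \emph{complete} if $\Hom_R(\M_A[S],V)\to V(S)$ is bijective for all extremally disconnected $S$.
\end{definition}

It turns out that everything is governed by one classical condition from several complex variables, cf.~\cite{Hefer}.

\begin{definition} Let $A^{(2)}\subset \Z[[t,t']]$ consist of the series $\sum g_{\alpha\beta}t^\alpha t'^\beta$ with $|g_{\alpha\beta}|\leq w_\alpha w_\beta$ for some majorant $w$. We say that $A$ \emph{satisfies Hefer's lemma} if for every $f\in A$ one can write
\[
f(t)-f(t')=\sum_{i=1}^d (t_i-t_i')\,g_i(t,t'),\qquad g_i\in A^{(2)}.
\]
\end{definition}

For $d=1$, this asks that for each majorant $w$ there is a majorant $w'$ with $w_{i+j+1}\leq w'_iw'_j$ for all $i,j\geq 0$. Here is the main theorem.

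\begin{theorem}\label{thm:main} For a K\"othe ring $A\subset \Z[[t_1,\ldots,t_d]]$, the following conditions are equivalent.
\begin{enumerate}
\item The ring $A$ satisfies Hefer's lemma.
\item The cokernel of every map of complete modules is complete.
\item The pair $(R,\M_A)$ is an analytic ring.
\end{enumerate}
If they hold, then for all profinite sets $S$ and all complete $V$, the map
\begin{equation}\label{eq:main}
R\intHom_R(\M_A[S],V)\to R\intHom_R(R[S],V)
\end{equation}
is an isomorphism.
\end{theorem}

Condition (3) means that \eqref{eq:main} is an isomorphism when $S$ is extremally disconnected and $V$ is the kernel of a map between direct sums of modules $\M_A[S_i]$, with $S_i$ extremally disconnected, \cite[Definition 6.12]{Analytic}. By \cite[Proposition 7.5]{Condensed}, it has the following consequences. The complete modules form an abelian category, closed under limits, colimits and extensions, with compact projective generators $\M_A[S]$. There is a completion functor and a completed tensor product. The derived category of complete modules embeds fully faithfully into that of condensed $R$-modules, as the complexes with complete cohomology. In particular, (3) implies (2).

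The theorem of Clausen and Scholze is the case $A=\Z[[T]]_{>r}$, after inverting $T$; see Remark~\ref{rem:recover}. Lecture VI contains further examples:
\begin{enumerate}
\item the series that converge absolutely near a given compact subset of $\mathbb C^d$;
\item the series that converge on an open disc of radius $r\leq 1$, and those that are smooth up to the boundary of a disc of radius $r<1$;
\item rings of divergent series, such as Gevrey classes and all of $\Z[[T]]$.
\end{enumerate}
We also deduce that $S\mapsto \varprojlim_n (B/I^n)[S]$ is an analytic ring structure for every finitely generated ring $B$ and ideal $I$.

Apart from \cite{Analytic}, the closest earlier results are in the light condensed setting. The free modules over the gaseous base ring of Clausen and Scholze \cite{Stacks} are given by polynomial growth in one variable. Qin \cite{Qin} characterizes light liquid real vector spaces by the invertibility of operators on a binary tree, and computes the resulting derived completion using controlled integral resolutions.

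Our proof is also the computation of a derived completion. It has two independent parts. The first, in Lecture III, does not involve the ring at all. It shows that in the Breen--Deligne resolution of suitable normed groups, a cycle made of $N$ bounded cells can be filled by $N\log^{O(1)}N$ bounded cells. This reduces the problem to the exactness of the Koszul complex of the diagonal.\footnote{For locally convex algebras, exactness of this complex is Taylor's condition that $\mathbb C[t]\to A$ be a localization, \cite{Taylor}. The dyadic summation that produces the logarithms goes back, in degree one, to Kalton \cite{Kalton}.} The second part, in Lecture IV, shows that Hefer's lemma makes these logarithms harmless, and that it forces enough convexity on the growth condition to make the Koszul complex exact in all degrees.

\section{Lecture II: Reduction to a derived completion}

Fix a K\"othe ring $A$ and write $\M=\M_A$. We also need the version in twice as many variables,
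\[
\M^{(2)}[S]=\bigcup_w\ \prod_{\alpha,\beta}\Z[S]_{\leq w_\alpha w_\beta}\,t^\alpha t'^\beta,
\]
which we regard as an $R$-module through the variables $t'$. These modules are filtered unions of profinite sets, to which we refer as \emph{balls}. In particular, they are quasiseparated.

\begin{lemma}\label{lem:free} Let $V$ be a direct sum of modules $\M[S_i]$ with $S_i$ profinite, or let $V=\M^{(2)}[\ast]$. For any profinite set $S$, every map $f:S\to V$ extends uniquely to an $R$-linear map $\M[S]\to V$.
\end{lemma}

\begin{proof} In the first case, $f$ factors over the ball of a majorant $w'$ in some $\M[S']$, where $S'$ is a finite disjoint union of the $S_i$. Its components extend to homomorphisms $f_\beta:\Z[S]\to \Z[S']$ of norm at most $w'_\beta$. The formula
\begin{equation}\label{eq:extend}
\sum \mu_\alpha t^\alpha\mapsto \sum f_\beta(\mu_\alpha)t^{\alpha+\beta}
\end{equation}
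takes the ball of $w$ into the ball of $ww'$, and gives an extension. The same formula, in the variables $t'$, works in the second case. The extension is unique because $V$ is quasiseparated and the polynomials are dense in every ball of $\M[S]$.
\end{proof}

\begin{proof}[Proof that (2) implies (1) in Theorem~\ref{thm:main}] The module $V=\M^{(2)}[\ast]/(t_1-t_1',\ldots,t_d-t_d')$ is the cokernel of a map of complete modules, so it is complete. The two maps $\M[\ast]\to V$ given by $f\mapsto f(t)$ and $f\mapsto f(t')$ are $R$-linear and agree on $1$. So they are equal. On underlying modules, this is Hefer's lemma.
\end{proof}

It remains to show that (1) implies that \eqref{eq:main} is an isomorphism. This will give (3), as a kernel of a map of complete modules is complete.

\begin{remark}\label{rem:points} We will check exactness as follows. Suppose that the terms of a complex are filtered unions of profinite balls. The cycles in a given ball form a closed subset. If all its points are boundaries of points of one fixed ball in the next term, then this closed subset lies in the image of the differential, since surjections of profinite sets are covers.
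\end{remark}

By Lemma~\ref{lem:free}, the rule $R[S]\mapsto \M[S]$ for extremally disconnected $S$ is an additive functor. Extend it by colimits to all condensed $R$-modules, and let $L$ be the left derived functor. It commutes with filtered colimits.

\begin{lemma}\label{lem:descent} For every profinite set $S$, one has $L(R[S])=\M[S]$.
\end{lemma}

\begin{proof} We argue as in \cite[Proposition 10.1]{Analytic}. Let $S_\bullet\to S$ be a hypercover by extremally disconnected sets. On underlying simplicial sets it is a homotopy equivalence. Hence a cycle in $\Z[S_m]_{\leq n}$ of the augmented complex is the boundary of a point of $\Z[S_{m+1}]_{\leq Cn}$, with $C$ depending only on $m$. By Remark~\ref{rem:points}, $\M[S_\bullet]$ is a resolution of $\M[S]$.
\end{proof}

\begin{proposition}\label{prop:formal} If $N$ is a condensed $R$-module with $LN=0$, then $R\intHom_R(N,V)=0$ for all complete $V$.
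\end{proposition}

\begin{proof} Resolve $N$ by direct sums $P_m$ of modules $R[S]$ with $S$ extremally disconnected. The complex $LP_\bullet$ is exact, and its terms and its modules of cycles are complete. Maps out of $LP_m$ lift along surjections of complete modules, so $LP_\bullet$ is contractible. Thus $\Hom_R(P_\bullet,V)=\Hom_R(LP_\bullet,V)$ is exact, and $R\Hom_R(N,V)=0$.

For the internal Hom, it suffices to show that $L(N\otimes \Z[S'])=0$ for all profinite $S'$. As $\Z[S']$ is flat, Lemma~\ref{lem:descent} shows that this complex arises from $LP_\bullet$ by replacing each $\M[S]$ by $\M[S\times S']$. This replacement is an additive functor: in \eqref{eq:extend}, replace $f_\beta$ by $f_\beta\otimes 1$. So it preserves contractibility.
\end{proof}

Our task is therefore to show that $L(R[S])\to L(\M[S])$ is an isomorphism.

\section{Lecture III: An isoperimetric inequality}

In this lecture there are no condensed sets. A \emph{normed group} is an abelian group $G$ with a symmetric subadditive function $\|\cdot\|:G\to \R_{\geq 0}$ vanishing at $0$. We write $a\lesssim b$ if $a\leq Cb\log^C(2+b)$ for some constant $C$.

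Recall the Breen--Deligne resolution \cite[Theorem 4.5]{Condensed}. It is a resolution $Q(G)\to G$, functorial in the abelian group $G$, such that $Q_0(G)=\Z[G]$ and each $Q_m(G)$ is a finite direct sum of groups $\Z[G^a]$. By Yoneda, the differentials are finite integral combinations of maps induced by integer matrices.

We call the basis elements of $Q_m(G)$ \emph{cells}. The norm $\|x\|$ of a cell is the largest norm of its entries. For a chain $\sum n_xx$ we define
\[
\text{length}=\sum |n_x|,\qquad \text{mass}=\sum |n_x|(1+\|x\|),\qquad \text{width}=\max_{n_x\neq 0}\|x\|.
\]
In degree $0$, a cycle means an element of the kernel of $Q_0(G)\to G$. All constants may depend on the degree.

\begin{definition} A normed group $G$ \emph{has small fillings} if:
\begin{enumerate}
\item every $g\in G$ is the image of a $0$-chain of uniformly bounded width and of length $\lesssim 1+\|g\|$;
\item for all $m\geq 0$ and $C$ there is $C'$ such that every $m$-cycle of width $\leq C$ and length $N$ bounds a chain of width $\leq C'$ and length $\lesssim N$.
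\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:fill} Let $(S_i)_i$ be a family of sets and let $a:\bigsqcup_i S_i\to (0,1]$ be any function. The group $G$ of all functions $g:\bigsqcup_iS_i\to \Z$ with
\[
\|g\|=\sup_i\sum_{s\in S_i}a(s)|g(s)|<\infty
\]
has small fillings.
\end{theorem}

We use two tools. The first is subdivision, as in the proof of excision for singular homology. The sum map $G^2\to G$ lifts to $Q(G^2)\to Q(G)$ in two ways: by functoriality, and as the sum of the maps induced by the two projections. The terms of $Q(G^2)$ are projective functors of $G$, so there is a natural homotopy $H$ between these lifts. (Such a homotopy is also central in \cite[Lecture IX]{Analytic}.)

A \emph{subdivision of depth $k$} of $G$ is a family of endomorphisms $p_u$, indexed by the binary words of length $|u|\leq k$, with $p_\emptyset=1$ and $p_u=p_{u0}+p_{u1}$. It gives chain maps $\eta_l=\sum_{|u|=l}Q(p_u)$ and homotopies $H_l=\sum_{|u|=l}H\circ Q(p_{u0},p_{u1})$ with
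\begin{equation}\label{eq:subdivide}
\eta_0=1,\qquad \eta_l-\eta_{l+1}=\partial H_l+H_l\partial.
\end{equation}

The second tool allows us to pass estimates through exact sequences. A \emph{weighted set} is a set $B$ with a function $\omega:B\to [1,\infty)$. A map $f$ of weighted sets is \emph{controlled} if $\omega(f(b))\lesssim \omega(b)$. These form a category, which we make small by bounding cardinalities. Let $\h_B$ be the presheaf represented by $B$. A normed group $G$ is weighted by $1+\|\cdot\|$, and then $\h_G$ is an abelian presheaf. Give $\Z[B]$ the norm $\sum|n_b|\omega(b)$; a controlled map $B\to B'$ induces a controlled map $\Z[B]\to\Z[B']$. Let $F$ be the colimit-preserving endofunctor of abelian presheaves that sends the projective generator $\Z[\h_B]$ to $\h_{\Z[B]}$, and let $F_i$ be its left derived functors.

Let $P\subset \h_G$ be an abelian subpresheaf of the form $\bigcup_C \h_{B_C}$, for an increasing sequence of subsets $B_C\subset G$. The terms of the resolution $Q(P)$ are filtered colimits of projectives. So $F_\ast(P)$ is the homology of the subcomplex of $\h_{Q(G)}$ formed by the families of chains, of controlled mass, whose entries all lie in one $B_C$. Call $P$ \emph{good} if
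\[
F_0(P)\xrightarrow{\ \sim\ }\h_G\qquad\text{and}\qquad F_i(P)=0\ \text{ for } i>0.
\]
Evaluating on the weighted set $G$, and on the weighted sets of all cycles with entries in $B_C$, we see that this is equivalent to two estimates. Each $g\in G$ is the image of a chain of mass $\lesssim 1+\|g\|$ with entries in a fixed $B_C$. Each cycle of mass $N$ with entries in $B_C$ bounds a chain of mass $\lesssim N$ with entries in a fixed $B_{C'}$. In particular, $G$ has small fillings if and only if the subpresheaf $\h^b_G\subset\h_G$ of bounded families is good.

The long exact sequence gives a two-out-of-three property. If bounded homomorphisms induce exact sequences $0\to \h_{G'}\to \h_G\to \h_{G''}\to 0$ and $0\to P'\to P\to P''\to 0$, and two of $P',P,P''$ are good, then so is the third.

We first control the mass, without controlling the width.

\begin{proposition}\label{prop:mass} For every normed group $G$, the presheaf $\h_G$ is good. Thus a cycle of mass $N$ in $Q(G)$ bounds a chain of mass $\lesssim N$.
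\end{proposition}

\begin{proof} Let $B$ be a weighted set, and let $P_B\subset \h_{\Z[B]}$ consist of the families whose coefficients are uniformly bounded. We first show that $P_B$ is good. An element $\sum n_bb$ is the image of $\sum n_b[b]$, which gives the first estimate.

Let $z$ be a cycle of mass $N$ whose entries have coefficients bounded by $C$. Only $O(N)$ elements of $B$ occur in $z$. Partition $B$ into $2^k$ sets, each containing at most one of them, with $k=O(\log(2+N))$. The coordinate projections give a subdivision of depth $k$, and $z-\eta_kz=\partial\sum_{l<k}H_lz$. Now $\sum_{|u|=l}\|p_ug\|=\|g\|$, and nonzero elements have norm at least $1$. So modulo $Q(0)$, the chains $\eta_kz$ and $H_lz$ have mass $O(N)$.

Still modulo $Q(0)$, the chain $\eta_kz$ is a sum of cycles in the complexes $Q(\Z b)/Q(0)\cong Q(\Z)/Q(0)$, all supported on a fixed finite set of cells. Such cycles form a finitely generated free group, over which $\partial$ has a linear section. This fills them with total mass $O(N)$. What is left is a cycle of length $\lesssim N$ in $Q(0)$, which is an exact complex of finitely generated free groups, and we fill it in the same way. All entries used have bounded coefficients. So $P_B$ is good.

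Next we use binary expansions. Write $\Z[B\times \N]=\Z[B][X]$, with $\omega(bX^k)=2^k\omega(b)$. The sequence
\[
0\to \h_{\Z[B\times\N]}\xrightarrow{X-2}\h_{\Z[B\times \N]}\to \h_{\Z[B]}\to 0
\]
is exact, and stays so if the first two terms are replaced by $P_{B\times\N}$. Indeed, binary expansion is a norm-preserving section with coefficients in $\{0,\pm 1\}$. And if $f=(X-2)g$, then $g_k=-2^{-k-1}\sum_{l\leq k}2^lf_l$. So $g$ has bounded coefficients if $f$ does, and $\|g\|\leq \|f\|\deg f\lesssim \|f\|$. By two-out-of-three, $\h_{\Z[B]}$ is good.

For general $G$, the map $\Z[G]\to G$ has the controlled section $g\mapsto [g]$. Repeating this for the kernel, with the induced norm, gives a resolution of $\h_G$ by presheaves $\h_{\Z[B]}$. Hence $\h_G$ is good.
\end{proof}

\begin{proposition}\label{prop:width} A normed group $G$ has small fillings if it has the following two properties.
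\begin{enumerate}
\item Each $g\in G$ is a sum of at most $1+\|g\|$ elements of norm $\leq 1$.
\item For every finite $E\subset G$ and every $k$, there is a subdivision of depth $k$ with
\[
\|p_ug\|\leq 2^{1-|u|}\|g\|+k+1+\log(1+|E|)\qquad\text{for all } g\in E \text{ and all } u.
\]
\end{enumerate}
\end{proposition}

\begin{proof} We first show that a cycle $z$ of bounded width and length $\leq N$, where $N\geq 2$, bounds a chain $y'$ of length $\lesssim N$ and width $O(\log N)$. By Proposition~\ref{prop:mass}, we have $z=\partial y$ with $y$ of mass $N'\lesssim N$. Write $y=\sum_{l<k}y_l$, where the cells of $y_l$ satisfy $2^l\leq 1+\|x\|<2^{l+1}$ and $k=O(\log N)$. Let $y_{>l}=\sum_{j>l}y_j$. Apply (2) to the entries of the cells of $y$ and of their boundaries, and put
\[
y'=\sum_{l<k}\big(\eta_ly_l+H_l\,\partial y_{>l}\big).
\]
By \eqref{eq:subdivide}, the boundary telescopes to $\partial y'=z$. Both $y_l$ and $\partial y_{>l}$ have length $O(2^{-l}N')$. Both have width $O(2^l)$, the latter because $\partial y_{>l}=z-\sum_{j\leq l}\partial y_j$. So $y'$ has length $O(kN')$ and width $O(\log N)$.

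Now we remove the logarithm from the width, by induction on the degree $m$. By (1) and the inductive hypothesis, we can construct, cell by cell, a chain map $\rho$ on $Q(G)$ in degrees $\leq m$, over the identity of $G$, such that $\rho x$ has length $\lesssim 1+\|x\|$ and width at most a constant $C_0$. Likewise, Proposition~\ref{prop:mass} gives $\kappa$ with $1-\rho=\partial\kappa+\kappa\partial$ in degrees $\leq m$, such that $\kappa x$ has mass $\lesssim 1+\|x\|$. As $z=\rho z+\partial\kappa z$ for a cycle $z$, it is enough to treat cycles of width $\leq C_0$.

Let $C'$ be at least the width of $\kappa x$ for all $m$-cells $x$ of norm $\leq C_0$. Let $f(N)\leq\infty$ be the least length that suffices to fill every $m$-cycle of width $\leq C_0$ and length $\leq N$ by a chain of width $\leq C'$. For such a cycle $z$, write $y'=\sum n_xx$ for the chain found above. Then
\[
z=\partial\kappa z+\sum n_x\,\rho\partial x,
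\]
and each $\rho\partial x$ is a cycle of width $\leq C_0$ and length $O(\log^2N)$. Hence
\[
f(N)\leq cN(\log N)^c\big(1+f(c\log^2N)\big)\qquad\text{for } N\geq 3,
\]
with $c$ independent of $C'$. Choose $N_0\geq 3$ so that $c\log^2N\leq N-1$ and $cN(\log N)^c(1+c^2\log^4N)\leq N^2$ for all $N\geq N_0$. By Proposition~\ref{prop:mass}, we can choose $C'$ so that $f(N_0)<\infty$. Induction on $N$ gives $f(N)=O(N^2)$, and one more application of the inequality gives $f(N)\lesssim N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fill}] Define $G_\R$ and $G_{\R/\Z}$ like $G$, using functions with values in $\R$, respectively in $\R/\Z$ with its quotient norm. The sequence $0\to G\to G_\R\to G_{\R/\Z}\to 0$ is exact, the first map is isometric, and elements of $G_{\R/\Z}$ have lifts of the same norm. So the sequence stays exact under $\h$ and $\h^b$. By two-out-of-three, it suffices to apply Proposition~\ref{prop:width} to $G_\R$ and $G_{\R/\Z}$. Property (1) is clear for both, and for $G_\R$ we can take $p_u=2^{-|u|}$.

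For $G_{\R/\Z}$, fix $i$, and give each $s\in S_i$ an independent uniformly random binary word of length $k$. Let $p_u$ be the projection onto those $s$ whose word begins with $u$. For $g\in E$, the number $Y=\sum_{s\in S_i}a(s)|p_ug(s)|$ is a countable sum of independent variables with values in $[0,1]$. Therefore $\mathbb E e^Y\leq e^{2\mathbb EY}$, while $\mathbb EY\leq 2^{-|u|}\|g\|$. So $Y$ exceeds the bound in (2) with probability at most $e^{-k-1}/(1+|E|)$. There are at most $2^{k+1}|E|$ pairs $(u,g)$, so some choice of words works for all of them. We make such a choice for each $i$ separately.
\end{proof}

\section{Lecture IV: Entropy and convexity}

In this lecture, we assume that $A$ satisfies Hefer's lemma.

For $\gamma\in\N^d$, let $X(\gamma)$ be the box $\prod_i[0,\gamma_i]$, cut into unit cubes. It has $n_\gamma=\prod_i(2\gamma_i+1)$ cells, and $n_{\alpha+\beta}\leq n_\alpha n_\beta$. For a majorant $w$, define the \emph{capacity} of a cell $\sigma$ by
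\[
c_w(\sigma)=\min\{w_\alpha w_{\gamma-\alpha}\mid \alpha\text{ a vertex of }\sigma\}.
\]
Let $X_w(\gamma,c)\subset X(\gamma)$ be the subcomplex of the cells of capacity at least $c$. We use the supremum norm on $\R^d$ and $\R^{d+1}$, and we put $w^+_\alpha=\max_{\|\beta-\alpha\|\leq 1}w_\beta$.

\begin{lemma}\label{lem:hefer} Let $w$ be a majorant.
\begin{enumerate}
\item The families $(n_\alpha w_\alpha)_\alpha$ and $w^+$ are majorants.
\item There is a majorant $w'$ such that for all $\gamma$, an edge path in $X_{w'}(\gamma,w_\gamma)$ joins $0$ to $\gamma$.
\item The family $(w_\alpha\log(2+w_\alpha))_\alpha$ is bounded by a majorant.
\end{enumerate}
\end{lemma}

\begin{proof} Write $w(t)-w(t')=\sum(t_i-t_i')g_i$, where $|g_{i,\alpha\beta}|\leq v_\alpha v_\beta$ for a majorant $v$. Then $\partial w/\partial t_i=g_i(t,t)$ is bounded by $v^2$. So majorants are stable under $\partial/\partial t_i$, as well as under multiplication by $t_i$. This gives (1).

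For (2), we may assume that $\gamma\neq 0$ and $w_\gamma>0$. Attach the coefficient $g_{i,\alpha\beta}$ with $\alpha+e_i+\beta=\gamma$ to the edge of $X(\gamma)$ from $\alpha$ to $\alpha+e_i$. This is a flow of value $w_\gamma$ from $0$ to $\gamma$. Every cut therefore contains an edge that carries at least $w_\gamma/n_\gamma$ in absolute value, and such edges connect $0$ to $\gamma$. So $w'_\alpha=w_\alpha+n_\alpha v^+_\alpha$ works.

For (3), take $w'\geq w$ as in (2), with $w'_0\geq 1$, and suppose $w_\gamma>w_0'$. We may take the path to have at most $n_\gamma$ steps. Along it, $w'$ is positive and goes from $w_0'$ to at least $w_\gamma$. So some step $\alpha\to\alpha'$ satisfies
\[
w'_{\alpha'}/w'_\alpha\geq (w_\gamma/w_0')^{1/n_\gamma}\geq n_\gamma^{-1}\log(w_\gamma/w'_0).
\]
The coefficient of the series $w'^2$ at $\gamma+\alpha'-\alpha$ is then at least
\[
w'_{\alpha'}w'_{\gamma-\alpha}\geq n_\gamma^{-1}w_\gamma\log(w_\gamma/w_0').
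\]
Now use (1).
\end{proof}

Part (3) is the entropy bound that will absorb the logarithms of the last lecture. Next, we show that the paths in (2) force a form of convexity. Put
\[
\Gamma_w=\{(\alpha,s)\in \N^d\times\R\mid 1\leq e^s\leq w_\alpha\}\subset \R^{d+1}.
\]
Call a subset of $\R^{d+1}$ \emph{admissible} if it lies within bounded distance of some $\Gamma_w$. As $A$ is a ring, finite unions and finite sums of admissible sets are admissible.

\begin{proposition}\label{prop:scale} If $B$ is admissible and $0<\epsilon\leq 1$, then $\{\lambda g\mid \epsilon\leq\lambda\leq 1,\ g\in B\}$ is admissible.
\end{proposition}

\begin{proof} We claim that there is an admissible set $B'\supset B$ such that each $g\in B$ is joined to $0$ by a path in $B'\cap(g-B')$. Appending a segment of bounded length, we reduce to $B=\Gamma_w$. Let $g=(\gamma,s)$, and let $\alpha_j$ be the vertices of the path in Lemma~\ref{lem:hefer}~(2). The points $x_j=(\alpha_j,\min(s,\log w'_{\alpha_j}))$ and the points $g-x_j$ lie in $\Gamma_{w'}$. The polygonal path from $0$ through the $x_j$ to $g$ then stays within distance $1$ of $\Gamma_{w'}$, and also of $g-\Gamma_{w'}$. This proves the claim.

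Let $B_0=B\cup\{0\}$ and $B_{j+1}=B_j'+B_j'$. For each $x$ in the monoid $\bigcup_j B_j$, choose a path in $B_j'\cap (x-B_j')$, where $j$ is minimal with $x\in B_j$. In the notation of the appendix to this lecture, we have $\gen{g}_j\subset B_j$ for all $g\in B$. So the result follows from Proposition~\ref{prop:divide}.
\end{proof}

\begin{proposition}\label{prop:contract} For every majorant $w$ there are a majorant $w'$ and a constant $C$ with the following property. For all $\gamma$ and all $c\geq 1$, every reduced integral cellular cycle $z$ in $X_w(\gamma,c)$ bounds an integral chain in $X_{w'}(\gamma,c)$ of $\ell^1$-norm at most $Cn_\gamma^{d+1}\|z\|_1$.
\end{proposition}

\begin{proof} For an admissible set $B$, let $Z_B\subset \R^d$ be the projection of $B\cap((\gamma,\log c)-B)$. It is symmetric under $x\mapsto \gamma-x$. Say that a subset of $\R^d$, depending on $(\gamma,c)$, is \emph{allowed} if it lies in $Z_B$ for some $B$ that depends only on $w$. Bounded neighborhoods and finite unions of allowed sets are allowed, and $X=X_w(\gamma,c)$ is allowed. We assume that $X$ is nonempty. We use three facts.
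\begin{enumerate}
\item[(a)] For fixed $\epsilon>0$, the convex combinations of points of an allowed set in which all coefficients are $\geq\epsilon$ form an allowed set.
\item[(b)] The cells of $X(\gamma)$ within bounded distance of an allowed set lie in $X_{w'}(\gamma,c)$, for some $w'$ independent of $(\gamma,c)$.
\item[(c)] Each vertex $v$ of $X$ is joined to $\gamma/2$ by an $O(n_\gamma)$-Lipschitz path $P_v:[0,1]\to \R^d$, and the union of these paths is allowed.
\end{enumerate}
Here (a) follows from Proposition~\ref{prop:scale}, and (b) from Lemma~\ref{lem:hefer}~(1). For (c), apply Lemma~\ref{lem:hefer}~(2) to $v$. The resulting path from $0$ to $v$ lies in $X_{w'+w'w}(\gamma,c)$, since for each of its vertices $\xi$,
\[
w'_\xi(w'w)_{\gamma-\xi}\geq w'_\xi w'_{v-\xi}w_{\gamma-v}\geq w_vw_{\gamma-v}\geq c.
\]
By (a) and symmetry, $\gamma/2$ is allowed. So by (b), the same argument, with a larger majorant, joins a lattice point nearest to $\gamma/2$ to $0$. Taking simple edge paths gives (c).

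We now contract $X$ inside an allowed set.\footnote{The first homotopy below is modelled on the deformation of the diagonal into the fat wedge, from the theory of Lusternik--Schnirelmann category.} Let $\phi_v(x)=\min(1,2\max(0,1-\|x-v\|))$. For $x\in X$, the function $\phi_v(x)$ is nonzero only if $v$ is a vertex of the smallest cell containing $x$, and it is $1$ for at least one $v$. Consider
\[
\Phi(x,\tau)=x+2^{-d}\sum_v\big(P_v(\tau\phi_v(x))-v\big),\qquad 0\leq\tau\leq 1.
\]
This is the mean of $2^d$ points, namely the points $x+P_v(\tau\phi_v(x))-v$ with $\phi_v(x)\neq 0$, padded with copies of $x$. So the image of $\Phi$ is allowed, by (a).

Then move from $\Phi(x,1)$ to $\gamma/2$ along a straight line. Up to an error of at most $1$, a point on this line has the form $a\gamma/2+b\sum_ip_i$. This is a convex combination with $2^d-1$ points $p_i$ of an allowed set, and $a\geq 2^{-d}$. Rewrite $\gamma/2$ as the mean of all the $p_i$ and $\gamma-p_i$. Then all coefficients are at least $2^{-2d-1}$, and (a) applies again.

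Allowed sets lie within bounded distance of $X(\gamma)$, so we may compose with the nearest point retraction onto it. We get an $O(n_\gamma)$-Lipschitz homotopy $X\times[0,1]\to X(\gamma)$ from the inclusion to the constant map $\gamma/2$, with allowed image.

Cut $X\times[0,1]$ into cubes of side $1/N$, with $N=O(n_\gamma)$, whose images have diameter $\leq 1$. To each little cube, assign the smallest box with integer corners that contains its image. These boxes are acyclic and of bounded size. So there is an augmentation-preserving chain map $\Psi$ that sends each little cube to a chain of bounded norm in its box. On $X\times 0$, the composite of $\Psi$ with subdivision is the identity, as it is carried by the closed cells themselves. Up to sign, $\Psi(z\times[0,1])$ is thus a chain of norm $O(N^{d+1})\|z\|_1$ with boundary $z-z'$. Here $z'$ is a cycle of norm $O(N^d)\|z\|_1$ in the smallest cell containing $\gamma/2$, and we fill it there. By (b), everything lies in a suitable $X_{w'}(\gamma,c)$.
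\end{proof}

\section*{Appendix to Lecture IV: Some convex geometry}

Let $\Gamma\subset\R^n$ be an additive submonoid, with $n\geq 1$. Suppose that for each $x\in\Gamma$ we have chosen a path $P_x$ from $0$ to $x$, such that $P_x$ and $x-P_x$ lie in $\Gamma$. For $g\in\Gamma$, define increasing subsets $\gen{g}_j\subset\Gamma$ by
\[
\gen{g}_0=\{0,g\},\qquad \gen{g}_{j+1}=Y_j+Y_j,\qquad Y_j=\bigcup_{x\in\gen{g}_j}P_x\cup(x-P_x).
\]
Induction shows that
\begin{equation}\label{eq:depth}
x\in\gen{g}_j\quad\Longrightarrow\quad \gen{x}_i\subset\gen{g}_{i+j}\quad\text{and}\quad 2^jg-x\in\gen{g}_{2j}.
\end{equation}

\begin{proposition}\label{prop:divide} For each $0<\epsilon\leq 1$ there is an integer $J$, depending only on $n$ and $\epsilon$, such that $\lambda g\in\gen{g}_J$ for all $g\in\Gamma$ and all $\lambda\in[\epsilon,1]$.
\end{proposition}

We need two lemmas. The first uses a degree argument of a kind that is familiar for sums of continua, cf.~\cite{BJJ}. The second is a variant of the Shapley--Folkman lemma.

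\begin{lemma}\label{lem:large} Let $M=n(n+2)$. For $x\in\Gamma$ and all real $\lambda\geq M$, one has $\lambda x\in\gen{x}_{\lfloor\lambda\rfloor}$.
\end{lemma}

\begin{proof} The set $\Delta=P_x-P_x$ is compact, symmetric and path-connected, and contains $0$ and $x$. Choose a basis $v_1,\ldots,v_k\in\Delta$ of its span with maximal volume. In this basis, $\Delta\subset[-1,1]^k$. Choose paths $c_j$ in $\Delta$ from $0$ to $v_j$. The map $(\tau_j)_j\mapsto\sum c_j(\tau_j)$ induces a self-map of $\R^k/\Z^k$ that is homotopic to the identity, and hence surjective. So for $0\leq\theta\leq 1$ we have $\theta x=\sum c_j(\tau_j)+\sum m_jv_j$ with integers $m_j$, and necessarily $|m_j|\leq k+1$. Thus $\theta x$ is a sum of $M$ elements of $\Delta$. As $x+\Delta\subset\gen{x}_1$, it follows that $\lambda x$ is a sum of $\lfloor\lambda\rfloor$ elements of $\gen{x}_1$.
\end{proof}

\begin{lemma}\label{lem:round} Let $x_1,\ldots,x_N\in\R^k$ and $0<\mu\leq\frac 12$. One can write $\mu\sum x_l=\sum\theta_lx_l$, where $\theta_l\in\{0,1\}$ except for at most $k\lceil 2k/\mu\rceil$ indices, and $\theta_l\in[\mu/2,1]$ for these.
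\end{lemma}

\begin{proof} Let $m=\lceil 2k/\mu\rceil$. Set aside, $m$ times in succession, a basis of maximal volume of the span of the remaining vectors, chosen among them. Give all vectors set aside the coefficient $\mu$. For the other vectors, take a vertex of the polytope $\{0\leq\theta_l\leq 1,\ \sum(\theta_l-\mu)x_l=0\}$. It has at most $k$ fractional coordinates, which we replace by $0$. By maximality, the resulting error has coordinates in $[-k,k]$ in each of the $m$ bases. Distributing it equally over these bases changes their coefficients by at most $\mu/2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:divide}] We prove the following by induction on $k$. For each $\epsilon$ there is $J(k,\epsilon)$ such that for every linear map $q:\R^n\to\R^k$, every $g\in\Gamma$ and every $\lambda\in[\epsilon,1]$, some $h\in\gen{g}_{J(k,\epsilon)}$ has $q(h)=\lambda q(g)$. The proposition is the case $q=\mathrm{id}$. We may assume $q(g)\neq 0$, so that $k\geq 1$. Put
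\[
\mu=\epsilon/2M,\qquad b=k\lceil 2k/\mu\rceil,\qquad J'=J(k-1,\mu/2).
\]
Choose an integer $N$ with $b(2^{J'}+2)/N\leq\mu/2$, and let
\[
j=N+2J',\qquad Y=\gen{g}_j\cup(2^jg-\gen{g}_j)\subset\gen{g}_{2j}.
\]

Suppose first that $-q(g)/N$ lies in the convex hull of $q(Y)$. Write it as a convex combination $\sum_{i=0}^k\lambda_iq(y_i)$ with $y_i\in Y$. Let $s=N((k+1)M2^j-\lambda)\geq 0$, and put
\[
h=\sum_{i=0}^k\big((M+s\lambda_i)y_i+M(2^jg-y_i)\big).
\]
Then $q(h)=\lambda q(g)$. By Lemma~\ref{lem:large}, $h\in\gen{g}_J$ for some $J$ depending only on $n$, $k$ and $\epsilon$.

Otherwise, there is a linear functional $\pi$ on $\R^n$ that factors over $q$, does not vanish identically on $Y$, and satisfies $\pi\geq-\pi(g)/N$ on $Y$. As $0\in Y$, we have $\pi(g)\geq 0$. As $Y=2^jg-Y$, we cannot have $\pi(g)=0$. So we can normalize $\pi(g)=1$. Applying the intermediate value theorem repeatedly along the chosen paths, write
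\[
g=g_1+\ldots+g_N,\qquad g_l\in\gen{g}_N,\qquad \pi(g_l)=1/N.
\]
Lemma~\ref{lem:round} gives $\mu q(g)=\sum\theta_lq(g_l)$. If $\theta_l\in\{0,1\}$, let $h_l=\theta_lg_l$. For the at most $b$ other indices, the inductive hypothesis gives $h_l\in\gen{g_l}_{J'}$ with $q(h_l)\equiv\theta_lq(g_l)$ modulo $\R\, q(g)$. By \eqref{eq:depth}, both $h_l$ and $2^{J'}g_l-h_l$ lie in $Y$. Therefore $|\pi(h_l)-\theta_l/N|\leq(2^{J'}+2)/N$.

It follows that $h'=\sum h_l$ satisfies $q(h')=\nu q(g)$ with $|\nu-\mu|\leq\mu/2$. Then $M\leq\lambda/\nu\leq 2/\mu$, and by Lemma~\ref{lem:large} we can take $h=(\lambda/\nu)h'$.
\end{proof}

\section{Lecture V: End of proof}

We continue to assume that $A$ satisfies Hefer's lemma. First, we translate Lecture III into condensed terms.

\begin{proposition}\label{prop:kunneth} Let $G$ be a condensed abelian group that is an increasing union of profinite subsets $G_{\leq n}$, $n\in\N$. Assume that on underlying sets, these are the closed balls of a norm with small fillings. Then
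\[
L(G\otimes_\Z R)=\bigcup_v\ \prod_\beta G_{\leq v_\beta}\,t'^\beta,
\]
placed in degree $0$, where $v$ runs over the majorants.
\end{proposition}

\begin{proof} Write $Q_m(G)=\bigcup_C\Z[K_{m,C}]$, where $K_{m,C}$ is the profinite set of $m$-cells of norm $\leq C$. By Lemma~\ref{lem:descent}, $L(G\otimes R)$ is computed by the complex with terms
\[
\bigcup_{C,v}\ \prod_\beta\Z[K_{m,C}]_{\leq v_\beta}\,t'^\beta.
\]
It has an augmentation to the right-hand side, and all maps act on each coefficient separately. A cycle in the ball of $(C,v)$ is a family of cycles of width $\leq C$ and lengths $\leq v_\beta$. These have fillings of width $\leq C'$ and lengths $\lesssim v_\beta$. By repeated use of Lemma~\ref{lem:hefer}~(3), such lengths are bounded by a majorant that depends only on $m$, $C$ and $v$. The same reasoning shows that the augmentation is surjective. We conclude by Remark~\ref{rem:points}.
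\end{proof}

Second, we translate Lecture IV.

\begin{proposition}\label{prop:koszul} For every profinite set $S$, the Koszul complex of $t_1-t_1',\ldots,t_d-t_d'$ on $\M^{(2)}[S]$ is a resolution of $\M[S]$, via the map $t'\mapsto t$.
\end{proposition}

\begin{proof} For $I\subset\{1,\ldots,d\}$, let $e_I=\sum_{i\in I}e_i$. Identify the monomial $t^\alpha t'^\beta$ in the summand indexed by $I$ with the cube $[\alpha,\alpha+e_I]$ of $X(\alpha+e_I+\beta)$. The Koszul differential becomes the cellular one. For this cube $\sigma$, we have $w_\alpha w_\beta\leq c_{w^+}(\sigma)$ and $c_w(\sigma)\leq w^+_\alpha w^+_\beta$. So the Koszul complex is
\[
\bigcup_w\ \prod_\gamma\ \prod_{\sigma\subset X(\gamma)}\Z[S]_{\leq c_w(\sigma)}\cdot\sigma.
\]

Fix $w$, and consider $\gamma$ with $X_w(\gamma,1)$ nonempty. Choose a vertex $o$ of maximal capacity. We define a chain $h(\sigma)$ for each cell $\sigma$ of $X_w(\gamma,1)$, by induction on the dimension. It is a filling, given by Proposition~\ref{prop:contract} with $c=c_w(\sigma)$, of the cycle $\sigma-o$ if $\sigma$ is a vertex, and of the cycle $\sigma-h(\partial\sigma)$ otherwise. This is possible because the faces of $\sigma$ have capacity at least $c_w(\sigma)$. The majorant is enlarged once in each dimension. So there are $w'$ and $C$, independent of $\gamma$ and $\sigma$, such that $h(\sigma)$ lies in $X_{w'}(\gamma,c_w(\sigma))$ and has norm at most $Cn_\gamma^C$.

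If $\mu$ is a cycle of the augmented complex in the ball of $w$, then $\mu=\partial h(\mu)$. A cell $\tau$ can occur in $h(\sigma)$ only if $c_w(\sigma)\leq c_{w'}(\tau)$. So the coefficient of $\tau$ in $h(\mu)$ has norm at most $Cn_\gamma^{C+1}c_{w'}(\tau)$. Using $n_\gamma\leq n_\alpha n_{\gamma-\alpha}$ and Lemma~\ref{lem:hefer}~(1), we see that $h(\mu)$ lies in a fixed ball. The augmentation is clearly surjective.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{thm:main}] The group $\M[S]$ is the filtered union, over all majorants $w$, of the groups
\[
G_w=\bigcup_n\ \prod_\alpha\Z[S]_{\leq nw_\alpha}.
\]
On underlying sets, $G_w$ is of the form in Theorem~\ref{thm:fill}: take one copy of $S$ for each $\alpha$ with $w_\alpha>0$, and let $a=1/w_\alpha$ on it. Hence Proposition~\ref{prop:kunneth} gives
\[
L(\M[S]\otimes_\Z R)=\M^{(2)}[S].
\]
Every condensed $R$-module $M$ is resolved by the Koszul complex of the operators $t_i\otimes 1-1\otimes t_i$ on $M\otimes_\Z R$. So $L(\M[S])$ is the complex of Proposition~\ref{prop:koszul}, and thus is $\M[S]$. Under this identification, the map from $L(R[S])=\M[S]$ is the identity. Therefore $L(\M[S]/R[S])=0$, and Proposition~\ref{prop:formal} shows that \eqref{eq:main} is an isomorphism.
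\end{proof}

\begin{remark}\label{rem:recover} Let us check that this contains all of \cite[Theorem 6.11]{Analytic}, to which Theorems 6.5 and 6.10 are reduced there. Take $A=\Z[[T]]_{>r}$, which visibly satisfies Hefer's lemma. The only additional claim concerns a fixed radius $r<r'<1$. Let $G$ be the module of series $\sum_{n\geq 0}\mu_nT^n$, $\mu_n\in\Z[S]$, with the profinite balls given by the norm $\sum r'^n\|\mu_n\|$.

Theorem~\ref{thm:fill} applies to $G$, with the single set $\N\times S$. So $LG$ is the cone of the injective map $T-T'$ on the series $f=\sum f_{ij}T^iT'^j$ that satisfy $\sum_ir'^i\|f_{ij}\|=O(s^{-j})$ for some $r<s<r'$. For such $f$, we have $f(T',T')\in\M[S]$. Moreover, $f(T,T')-f(T',T')=(T-T')g$, where $g_{ij}=\sum_{l\leq j}f_{i+l+1,j-l}$, and
\[
\sum_ir'^i\|g_{ij}\|=O\Big(\sum_{l\leq j}r'^{-l-1}s^{l-j}\Big)=O(s^{-j}).
\]
Thus $LG=\M[S]$, and $R\intHom_R(G/R[S],V)=0$ for all complete $V$. The targets in loc.~cit.\ are complete modules on which $T$ is invertible. So we may invert $T$ in the source, and then it makes no difference to work over $\Z[T^{-1}]$.
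\end{remark}

\section{Lecture VI: Some examples}

\begin{example} Let $d=1$. Each of the following conditions on the coefficients $a_n$ defines a K\"othe ring with $w_{i+j+1}\leq w'_iw'_j$, and hence an analytic ring. Inverting $T$ gives the corresponding theory for Laurent series.
\begin{enumerate}
\item For fixed $0<r\leq 1$: one has $|a_n|\leq C(n+2)^Cr^{-n}$ for some $C$. Here we use $i+j+3\leq (i+2)(j+2)$. For $r=1$, this is the growth condition of the gaseous theory.
\item For fixed $0<r\leq 1$: the series converges for $|T|<r$. Here $w_n\leq r^{-n}e^{\phi(n)}$ for a concave function $\phi\geq 0$ with $\phi(n)=o(n)$, and such a $\phi$ is subadditive.
\item For fixed $0<r<1$: one has $|a_n|r^n=O(n^{-k})$ for all $k$. Put $\epsilon_n=\sup_{m\geq n}w_mr^m$, and take $w'_n=\lceil r^{-n-1}\sqrt{\epsilon_n}\,\rceil$.
\item For fixed $s>0$: one has $|a_n|\leq C^{n+1}n!^s$ for some $C$. Here we use $(i+j+1)!\leq 3^{i+j+1}\,i!\,j!$.
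\item No condition at all. Take $w'_n=1+\max_{m\leq 2n+1}w_m$.
\end{enumerate}
\end{example}

\begin{warning} The entropy bound of Lemma~\ref{lem:hefer}~(3) is not sufficient. The series with $|a_n|\leq C(n+2)^C2^{n-\sqrt n}$ form a K\"othe ring that satisfies parts (1) and (3) of that lemma. But Hefer's lemma fails, as one sees by taking $i=j$. So its complete modules are not closed under cokernels.
\end{warning}

In several variables, Hefer's lemma can be verified along paths. For a monotone edge path from $0$ to $\gamma$, one has
\[
t^\gamma-t'^\gamma=\sum(t_i-t_i')t^\alpha t'^\beta,
\]
where the sum runs over the edges $[\alpha,\alpha+e_i]$ of the path and $\beta=\gamma-\alpha-e_i$. So it suffices to find, for each majorant $w$, a majorant $w'$ and paths along which $w_\gamma\leq w'_\alpha w'_\beta$.

\begin{corollary} Let $K\subset\mathbb C^d$ be a nonempty compact set, and let $A\subset\Z[[t]]$ be the ring of series that converge absolutely in a neighborhood of $K$. Then $(R,\M_A)$ is an analytic ring.
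\end{corollary}

\begin{proof} A majorant $w$ converges at finitely many points $r\in\R_{>0}^d$ whose open polydiscs cover $K$. So $w_\gamma\leq Ce^{-\psi(\gamma)}$, where $C\geq 1$ and $\psi(x)=\max_r\sum x_i\log r_i$. The function $\psi$ is Lipschitz and positively homogeneous. For every $C'>0$, the formula $w'_\alpha=\lfloor C'e^{-\psi(\alpha)}\rfloor$ defines a majorant.

Follow a path within bounded distance of the segment from $0$ to $\gamma$. On each edge, we have $\alpha=\theta\gamma+O(1)$ and $\beta=(1-\theta)\gamma+O(1)$ for some $\theta\in[0,1]$. If $C'$ is large, then $w'_\alpha\geq w_\gamma^\theta$ and $w'_\beta\geq w_\gamma^{1-\theta}$ whenever $w_\gamma\geq 1$.
\end{proof}

\begin{corollary} Let $B$ be a finitely generated commutative ring, and let $I\subset B$ be an ideal. Then $S\mapsto\varprojlim_n(B/I^n)[S]$ is an analytic ring structure on $B$.
\end{corollary}

\begin{proof} Choose a surjection $R=\Z[x,y]\to B$, with two finite sets of variables, such that the $y$'s map to generators of $I$. Let $A=\Z[x][[y]]$. To check Hefer's lemma, follow a path that takes half of the $y$-steps, then all $x$-steps, and then the remaining $y$-steps. Define $w'_{\mu,\nu}$ as the maximum of $w_{\mu',\nu'}$ over $\mu'\geq\mu$ and $|\nu'|\leq 2|\nu|+2$, increased by $1$ if $\mu=0$; here $|\nu|$ is the total degree. This is a majorant with the required property.

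We have $\M_A[S]=\varprojlim_n(R/(y)^n)[S]$, with surjective transition maps. The $R$-module $B$ has a finite resolution by finite projective modules. Also, $\Z[S]$ is flat, and the systems $\mathrm{Tor}_i^R(B,R/(y)^n)$ with $i>0$ are pro-zero by Artin--Rees. Hence
\[
B\otimes^L_R\M_A[S]=\varprojlim_n(B/I^n)[S].
\]
These are complete $R$-modules, and so is the kernel $V$ of any map between direct sums of them. By adjunction, the isomorphism \eqref{eq:main} for $V$ is the required one over $B$.
\end{proof}

\end{document}
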